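\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\CP}{\mathbb{CP}}

\title{Casson handles, covers, and exotic holomorphic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct uncountably many properly embedded, smooth complex curves in $\cc^2$ that are topologically isotopic to a complex line but are pairwise smoothly inequivalent. This answers a question of Gompf. More generally, every connected, open, orientable surface underlies an uncountable family of exotically knotted complex curves. The construction also determines which topological isotopy classes of proper surfaces in $\cc^2$ contain complex curves.
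\end{abstract}

\maketitle

\section{Introduction}

Two smooth, properly embedded surfaces in $\rr^4$ are \emph{exotically knotted} if an isotopy through homeomorphisms of $\rr^4$ carries one to the other, but no smooth isotopy does. An \emph{exotic plane} is a surface related in this way to $\rr^2\times 0$. The first exotic planes were found by Freedman and Gompf in the 1980s, and Gompf has since shown that there are uncountably many \cite{Gom25}. See \cite{Eli26} for recent examples of other topological types.

This paper asks how much of this phenomenon survives among complex curves.

\subsection{Exotic holomorphic planes}
An algebraic embedding of $\cc$ in $\cc^2$ can always be straightened \cite{AM75}. Transcendental curves are more flexible. They realize all open orientable surfaces \cite{AL13}, and proper holomorphic disks can be topologically knotted \cite{BKW10}. Hayden \cite[Theorem~A]{Hay21b} found exotically knotted \emph{pairs} of proper holomorphic curves of every finite topological type \emph{other than the plane}. His obstruction is carried by the second homology of the double branched cover, which vanishes for an exotic plane.

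Gompf asked whether an exotic plane can be Lagrangian, symplectic, or holomorphic \cite[Problem~6.14]{Gom25}. Teng \cite{Ten25} gave an example that is isotopic to both a Lagrangian and a symplectic plane, and left the holomorphic case open. We settle that case. We also replace the pairs in Hayden's theorem by families of the largest possible cardinality, and remove all restrictions on the topological type.

\begin{mainthm}\label{thm:main}
Let $\mathcal F$ be any connected, open, orientable surface, of finite or infinite type. There are continuum many proper holomorphic curves in $\cc^2$, each diffeomorphic to $\mathcal F$, that are all isotopic through ambient homeomorphisms but have pairwise nondiffeomorphic double branched covers. In particular, no diffeomorphism of $\cc^2$ carries one to another.

When $\mathcal F=\rr^2$, the curves can be taken to be proper holomorphic embeddings of the open unit disk that are topologically isotopic to $\cc\times 0$.
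\end{mainthm}

The theorem does not prescribe the conformal structure of the curves. In particular, we do not decide whether an exotic plane can be biholomorphic to $\cc$.

\subsection{From Casson handles to complex curves}
Call a smooth, properly embedded surface in $\rr^4$ \emph{ribbon} if the squared radius restricts to a Morse function on it without local maxima. By the maximum principle, a generic translate of a complex curve is ribbon. In the topological category this is the only constraint.

\begin{mainthm}\label{thm:ribbon}
A properly embedded, orientable surface in $\cc^2$ is topologically isotopic to a proper holomorphic curve if and only if it is topologically isotopic to a ribbon surface.
\end{mainthm}

This is an analog for curves of Gompf's topological characterization of Stein surfaces \cite[Theorem~3.1]{Gom98}. We use his method of trading 2-handles for Casson handles to correct their framings. As in \cite{Gom25}, our Casson handles lie in the complement of the surface, and the resulting surfaces are distinguished by applying the method of DeMichelis and Freedman \cite{DF92} to branched covers.

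Two further ingredients are needed. The first is a compact \emph{complex} curve whose branched cover carries the gauge-theoretic obstruction. We use two oppositely oriented copies of a Lagrangian slice disk. The second addresses the fact that handle attachments produce curves in abstract Stein surfaces, rather than in $\cc^2$. Say that a Stein surface is \emph{standard} if it has an exhausting, strictly plurisubharmonic Morse function with exactly one critical point.

\begin{mainthm}\label{thm:realize}
If $V$ is a proper holomorphic curve in a standard Stein surface $M$, then there is an orientation-preserving diffeomorphism $M\to\cc^2$ carrying $V$ to a proper holomorphic curve.
\end{mainthm}

In \cite{BKW10,Hay21b}, a single compact piece of a curve is re-embedded using a Fatou--Bieberbach domain. Our curves have infinitely many critical points, so we build the curve and the domain together. We alternate Rudolph's construction of braided curves \cite{Rud83} with shears of $\cc^2$.

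\smallskip
\emph{Organization.} In \S\ref{sec:casson}, we turn ribbon surfaces into curves in standard Stein surfaces. In \S\ref{sec:exotic}, we produce uncountable exotic families of such curves. Theorem~\ref{thm:realize} is proved in \S\ref{sec:braid}, which is independent of the two preceding sections. Theorems~\ref{thm:main} and \ref{thm:ribbon} follow in \S\ref{sec:final}.

\smallskip
\emph{Conventions.} A proper holomorphic curve is a smooth complex curve that is closed as a subset. We write $D_r\subset\cc$ for the closed disk of radius $r$, and $\Sigma(M,F)$ for the double branched cover determined by linking number with $F$ modulo $2$. Corners are rounded without comment. Infinite handlebodies are built with a collar added at each stage, so they are open manifolds. Every orientation-preserving homeomorphism of $\rr^4$ is isotopic to the identity \cite{Qui82}, so to prove topological isotopy it suffices to give such a homeomorphism of pairs.

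\section{From Casson handles to Stein surfaces}\label{sec:casson}

\subsection{The topological construction}\label{subsec:top}
We recall what we need about Casson handles; see \cite{Fre82} and \cite[\S6.1]{GS99}. A \emph{kinky handle} is a 2-handle with finitely many signed self-plumbings. Attaching one along a framed circle $\gamma$ amounts to attaching a 1-handle for each self-plumbing and then a single 2-handle. The attaching circle of the 2-handle is $\gamma$, with a local Whitehead clasp inserted through each new 1-handle. Each new 1-handle carries a framed circle, its \emph{tip}, that runs over it once. A \emph{Casson handle} is obtained by attaching kinky handles to the tips, then to the new tips, and so on.

Relative to its attaching region, a Casson handle embeds smoothly in a 2-handle and is homeomorphic to an open 2-handle \cite{Fre82}. The \emph{excess} of a kinky handle is the signed count of its self-plumbings. We call a Casson handle \emph{$k$-positive} if its first stage has excess at least $k$ and all its other kinky handles have positive excess. By adding positive self-plumbings, one finds inside any Casson handle a $k$-positive one with the same framed attaching circle.

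Now let $F\subset\rr^4$ be an oriented, properly embedded surface that is transverse to $\partial B^4$ and ribbon outside $B^4$. We build $(\rr^4,F)$ from $(B^4,F\cap B^4)$ by passing the critical points of $F$ one at a time (cf.~\cite[\S6.2]{GS99}).
\begin{itemize}
\item A minimum contributes a 0-handle pair $(B^4,B^2)$, and a 1-handle that joins it to the rest and misses the surface.
\item The $i$th saddle contributes a 1-handle pair $[-1,1]\times(B^3,B^1)$, and a 2-handle $h_i$ that misses the surface. Its framed attaching circle $\gamma_i$ runs once over this 1-handle and returns parallel to the core of the band.
\end{itemize}
By general position, the $\gamma_i$ lie in the boundary of the union of the handles of index at most one. We can also arrange that $\gamma_j$ misses the belt sphere of the $i$th 1-handle pair for all $i<j$. Indeed, an intersection is removed by sliding $h_j$ over $h_i$ along an arc in that sphere, and the arc can avoid the finitely many points of the surface.

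Given Casson handles $\CH_1,\CH_2,\ldots$, let $(M,V)$ be the pair obtained by replacing each $h_i$ with $\CH_i$. Freedman's theorem immediately gives the following.

\begin{lem}\label{lem:homeo}
There is an orientation-preserving homeomorphism $(M,V)\cong(\rr^4,F)$.\qed
\end{lem}

\subsection{Stein structures}
Our next goal is to make $(M,V)$ holomorphic.

\begin{prop}\label{prop:stein}
Suppose that $(B^4,F\cap B^4)$ is diffeomorphic, respecting orientations, to the unit ball with a (possibly empty) smooth complex curve transverse to its boundary. There are integers $k_i$, each depending only on $F$ and $\CH_1,\ldots,\CH_{i-1}$, with the following property. If every $\CH_i$ is $k_i$-positive, then $M$ admits a standard Stein structure in which $V$ is a proper holomorphic curve.
\end{prop}

We first show that 1-handle pairs can be attached holomorphically. Our Stein domains and their curves always extend slightly past the boundary.

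\begin{lem}\label{lem:pair}
Let $W=\{\varphi\le c\}$ be a Stein domain and $C$ a smooth complex curve transverse to $\partial W$. The pair obtained by attaching an oriented 1-handle pair at two points $x_1,x_2\in C\cap\partial W$ is again a Stein domain with a complex curve, and its plurisubharmonic function has just one new critical point, of index one.
\end{lem}

\begin{proof}
Near $x_j$, choose holomorphic coordinates $(\zeta,w)$ in which $C=\{w=0\}$ and the complex tangent line to $\partial W$ at $x_j$ is the $w$-axis. Put $u=\varphi|_C$. The functions $\varphi$ and $u(\zeta)+|w|^2$ are strictly plurisubharmonic and have the same 1-jet at $x_j$. Interpolate between them in a tiny ball, using a cutoff that varies slowly with the logarithm of the distance to $x_j$. This change is $C^1$-small and preserves strict plurisubharmonicity. So we may assume that $\varphi=u(\zeta)+|w|^2$ near each $x_j$.

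Attach a 2-dimensional Weinstein 1-handle to $(C\cap W,-d^cu)$ inside these coordinate neighborhoods. This gives a surface $C'$, a function $u'$ with one new saddle, and a form $\lambda$ with $d\lambda>0$ and with $du'\wedge\lambda>0$ off the critical points. We take $(u',\lambda)$ to equal $(u,-d^cu)$ on $C\cap W$ and away from the handle and its feet. Near the saddle we take the standard model, in which $\lambda=-d^cu'$ for a local complex coordinate. The new critical value can be placed in $(c,c+\delta)$ for any $\delta>0$. The equation $\lambda=-d^cu'$ defines a complex structure on $C'$ for which $u'$ is strictly subharmonic.

Glue in the product of the altered part of $C'$ with a small $w$-disk, and extend $\varphi$ by $u'+|w|^2$. Over the altered part we have $u'\geq c$, so $\varphi\le c+\delta$ forces $|w|^2\le\delta$. For small $\delta$, the set $\{\varphi\le c+\delta\}$ is therefore compact, and it is the required domain.
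\end{proof}

We also use three known results.
\begin{enumerate}
\item[(S1)] Smoothly isotopic Legendrian links in a contact 3-manifold become Legendrian isotopic after sufficiently many stabilizations \cite{FT97,DG09}.
\item[(S2)] Suppose that a Legendrian link meets the belt sphere of a Weinstein 1-handle transversely in a single point. Then a positive and a negative stabilization of the component through that point can be removed together, by a Legendrian isotopy supported near the component and the sphere. This is the Legendrian light bulb trick; see Move~6 of \cite{Gom98} and \cite[Figure~7]{DG10}.
\item[(S3)] If the Weinstein structure of a Stein manifold $(M,J)$ is homotopic to one with Morse function $\psi$, then $\psi$ becomes an exhausting, strictly $J$-plurisubharmonic function after composition with diffeomorphisms of $M$ and $\rr$ \cite[Theorem~1.1(b) and Chapter~15]{CE12}.
\end{enumerate}
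Note that (S3) leaves $J$ unchanged, so complex curves remain complex.

\begin{proof}[Proof of Proposition~\ref{prop:stein}]
We build $M$ as a union of compact stages $M_n$, beginning with $M_0=B^4$. Say that a tip or a circle $\gamma_i$ is \emph{waiting} if its 1-handle is present but no kinky handle has yet been attached along it. To obtain $M_n$ from $M_{n-1}$, first attach the prescribed kinky handle along every waiting circle. Then attach the handles of index at most one belonging to the $n$th critical point of $F$ outside $B^4$, if there is one.

\smallskip
\emph{Step 1: the complex structure.} The 0-handle pairs are balls containing linear disks, and the 1-handle pairs are supplied by Lemma~\ref{lem:pair}. All other handles are attached away from the curve by Eliashberg's construction \cite{Eli90}, \cite[Chapter~8]{CE12}. Away from the attaching region, this construction only adds a thin collar, so the curve extends as a product.

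It remains to check the framings of the 2-handles. Make each waiting circle Legendrian by a $C^0$-small isotopy, so that it still misses the curve. Gompf's local models \cite[proof of Theorem~3.1]{Gom98} insert Legendrian clasps that raise its contact framing by twice the excess of the kinky handle. Since stabilization lowers the contact framing by one, every sufficiently large excess allows a Stein attachment with the prescribed framing. For $\gamma_i$, this defines $k_i$. For the tips in Gompf's models, any positive excess suffices. Each $M_{n-1}$ is a plurisubharmonic sublevel set in $M_n$, so $M$ is Stein and $V$ is a proper holomorphic curve.

\smallskip
\emph{Step 2: the Stein surface is standard.} By (S3), it suffices to cancel all but one critical point by a Weinstein homotopy. The curve plays no role in this step. Each additional 0-handle cancels against its connecting 1-handle, so we ignore these.

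We claim that, after homotopies on the individual cobordisms $M_n\setminus \operatorname{int}M_{n-1}$, there are sublevel sets $B_n$ with $B_0=M_0$ and $M_{n-1}\subset B_n\subset M_n$ such that:
\begin{enumerate}
\item[(a)] $M_n$ is obtained from $B_n$ by attaching 1-handles, one for each waiting circle;
\item[(b)] each of their belt spheres meets its own waiting circle once, and misses all the other circles that have yet to be used;
\item[(c)] $B_n$ is obtained from $B_{n-1}$ by attaching geometrically cancelling pairs of 1- and 2-handles.
\end{enumerate}
Assume this for $n-1$, and let $S_1,\ldots,S_m$ be the belt spheres in (b). The next kinky handles consist of new 1-handles, followed by 2-handles along a Legendrian link $\Lambda=\Lambda_1\cup\cdots\cup\Lambda_m$. Here $S_i$ meets $\Lambda$ in a single point, which lies on $\Lambda_i$.

The smooth light bulb trick across $S_i$ undoes each clasp of $\Lambda_i$, after which $\Lambda_i$ retracts off the new 1-handles. Hence $\Lambda$ is smoothly isotopic to a link that avoids the new 1-handles and still meets each $S_i$ once. This isotopy misses the new tips and the later circles $\gamma_j$. Apply (S1) in a small neighborhood of its trace. We find that some stabilization of $\Lambda$ is Legendrian isotopic to a link $\Lambda'$ in this position.

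After stabilizing both links further, away from the $S_i$, we may assume that each $\Lambda_i$ has received equally many positive and negative stabilizations. By (S2), $\Lambda$ itself is then Legendrian isotopic to $\Lambda'$, still in the complement of the circles to be used later.

This Legendrian isotopy induces a Weinstein homotopy, after which the 2-handles can be lowered below the new 1-handles \cite[Chapter~12]{CE12}. Let $B_n$ be the union of $M_{n-1}$ and these 2-handles. Then (a) and (c) hold. So does (b), because the unused circles have not been disturbed. This proves the claim.

Finally, cancel the pairs in (c) by a second Weinstein homotopy, performed separately on each $B_n\setminus\operatorname{int}B_{n-1}$. The $B_n$ exhaust $M$, so only the minimum in $B_0$ remains.
\end{proof}

\section{Exotic surfaces and their branched covers}\label{sec:exotic}

The aim of this section is the following Stein version of Theorem~\ref{thm:main}.

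\begin{thm}\label{thm:family}
For each connected, open, orientable surface $\mathcal F$, there is a proper surface $F\subset\rr^4$ diffeomorphic to $\mathcal F$, and there are proper holomorphic curves $V_x$ in standard Stein surfaces $M_x$, indexed by $x\in\{0,1\}^{\mathbb N}$, such that:
\begin{enumerate}
\item each $(M_x,V_x)$ is homeomorphic to $(\rr^4,F)$, preserving orientations;
\item each diffeomorphism type occurs only countably often among the $\Sigma(M_x,V_x)$.
\end{enumerate}
If $\mathcal F=\rr^2$, then $F$ is the standard plane.
\end{thm}

\subsection{The building block and its branched cover}
Let $K=\overline{9_{46}}$, and let $\Delta,\Delta'\subset B^4$ be its two standard ribbon disks. They can be realized as Lagrangian disks with Legendrian boundary, and they are exchanged by a symmetry of $K$; see \cite{Ekh16,CET21}. Their union is an unknotted sphere in $S^4$, which is the classical double slicing of $K$ \cite{Sum71}. Fix a tubular neighborhood $\Delta\times D_1$, let $X$ be the closure of its complement, and let $\mu\subset\partial X$ be the $0$-framed meridian of $K$.

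All the gauge theory we need is contained in the next statement.

\begin{thm}[DeMichelis--Freedman, Bi\v zaca--Gompf, Gompf]\label{thm:DF}
There are a Casson handle $\CH_0$ and a choice of $E\in\{\CP^2,\overline{\CP}{}^2\}$ with the following property. Suppose that
\[
X\subset R_1\Subset R_2\subset X\cup_\mu \CH_0,
\]
where $R_1$ and $R_2$ are open sets homeomorphic to $\rr^4$. Then, for every $n\geq0$, there is no smooth embedding $R_2\to R_1\# nE$ that is the identity on $X$. Here the connected sums are taken away from $X$.
\end{thm}

Up to orientation, $X\cup_\mu\CH_0$ is the small exotic $\rr^4$ of \cite{BG96} and \cite[\S9.3]{GS99}. It lies in a blown-up elliptic surface whose Donaldson invariants are changed by cutting out and regluing $X$. The theorem is the periodic-end obstruction of \cite{DF92}, in the form that allows blowups given in \cite{Gom93} and \cite[\S7]{Gom17}; see also \cite[\S3]{Gom18}. It is often phrased for topological radial families, and one passes to that setting by enlarging $R_1$ to a member of a radial family in $R_2$. We leave $E$ unspecified so that nothing below depends on conventions for mirror images.

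Let $S_0=\Delta\times\{\pm\frac12\}$, with the two disks given \emph{opposite} orientations.

\begin{lem}\label{lem:seed}
The oriented pair $(B^4,S_0)$ is diffeomorphic to the unit ball with a smooth complex curve transverse to its boundary.
\end{lem}

\begin{proof}
Complete the Lagrangian disk $\Delta$ to a Lagrangian $\rr^2$ with a conical end, parametrized so that the Liouville flow on the end is dilation. In a Weinstein neighborhood adapted to this end, the graph of $\epsilon\,dx_1$ is a disjoint Lagrangian plane. It too has a conical end, because $x_1$ is homogeneous of degree one. Thus $S_0$ is realized by an exact Lagrangian filling of a Legendrian link.

An oriented Lagrangian filling can be perturbed to a symplectic surface, with the given orientation and with positively transverse boundary \cite[\S4]{CGHS14}. Such a surface is equivalent to a positively braided surface by Boileau and Orevkov \cite{BO01}, and hence to a piece of an algebraic curve by Rudolph \cite{Rud83}.
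\end{proof}

Choose an arc $I\subset\partial\Delta$, and join the two disks by the band $\beta=I\times[-\frac12,\frac12]$, which respects their orientations. The disk $S_0\cup\beta$ is parallel into $S^3$ across the 3-ball $\Delta\times[-\frac12,\frac12]$. It therefore extends by a collar to the standard plane $P\subset\rr^4$.

Apply the construction of \S\ref{subsec:top} to $P$, starting from $(B^4,S_0)$. There is a single 2-handle. Replacing it with a Casson handle $\CH$ gives a pair $(R(\CH),P(\CH))$. Its double branched cover $\widetilde R(\CH)$ is homeomorphic to $\rr^4$ by Lemma~\ref{lem:homeo}. The generator $\mu$ of $H_1(X)$ links $S_0$ an even number of times, so $X$ lifts to two copies $X_1$ and $X_2$.

\begin{lem}\label{lem:cover}
There is a smooth embedding $\widetilde R(\CH)\to X\cup_\mu\CH$ that identifies $X_1$ with $X$.
\end{lem}

\begin{proof}
The double cover of $D_1$ branched over $\pm\frac12$ is an annulus $A$, so
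\[
\Sigma(B^4,S_0)=X_1\cup(\Delta\times A)\cup X_2,
\]
with each $X_i$ glued along one component of $\Delta\times\partial A$. The 1-handle pair lifts to a single 1-handle. The Casson handle lifts to two copies, whose attaching circles each run once over this 1-handle and return along one of the two lifts of the core of $\beta$.

Enlarge the second copy of $\CH$ to a genuine 2-handle, and cancel it against the 1-handle. What remains is $\Sigma(B^4,S_0)$ with one copy of $\CH$, attached in place of the 2-handle that the band $\beta$ contributes to the double branched cover \cite[\S6.3]{GS99}. Its attaching circle is the preimage of the core of $\beta$, framed by the preimage of $\beta$. This is the core circle of $\{\mathrm{pt}\}\times A$, with the product framing.

Now glue the exterior of $\Delta'$ to $X_2$ along the exterior of $K$, which is disjoint from that circle. Since $\Delta\cup\Delta'$ is unknotted, this enlarges $X_2$ to $S^1\times B^3\cong(\Delta\times S^1)\times[0,1]$, attached along $(\Delta\times S^1)\times0$. Together with $\Delta\times A$, it forms a collar on the solid torus $\Delta\times S^1\subset\partial X_1$. Absorbing this collar carries the framed attaching circle to $\mu$.
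\end{proof}

\subsection{Uncountable families}
The next lemma is the usual nesting construction for Casson handles \cite{Fre82,DF92}, with positivity imposed as in \cite[\S3]{Gom98}.

\begin{lem}\label{lem:nested}
For each $k$, there are $k$-positive Casson handles $\CH_x$, $x\in\{0,1\}^{\mathbb N}$, and embeddings of the pairs $(R(\CH_x),P(\CH_x))$ as open subsets of $(R(\CH_0),P(\CH_0))$ that fix $B^4$, such that $R(\CH_x)\Subset R(\CH_y)$ whenever $x<y$ lexicographically.
\end{lem}

\begin{proof}
Call an open subset of the pair $(R(\CH_0),P(\CH_0))$ a \emph{model} if it is identified, relative to $B^4$, with $(R(\CH),P(\CH))$ for a $k$-positive $\CH$. Models exist, because $\CH_0$ contains a $k$-positive Casson handle. A model $R$ is exhausted by compact sets $T_n\subset\operatorname{int}T_{n+1}$, where $T_n$ consists of $B^4$, the 1-handle and the first $n$ stages of its Casson handle.

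By Freedman's reimbedding theorems \cite{Fre82}, some finite initial tower of any Casson handle contains a whole Casson handle with the same framed attaching circle. Apply this above each tip of $T_n$, where $n\ge1$, and pass to $1$-positive Casson handles inside the ones obtained. This gives $m>n$ and a model $R'$ with $T_n\subset R'\subset T_m$ whose first $n$ stages are those of $R$.

Declare the two children of $(R,T_n)$ to be $(R',T'_{n+1})$, labeled $0$, and $(R,T_{m+1})$, labeled $1$. Iterating gives a binary tree. The union of the compact sets along a branch $x$ is a model $R(\CH_x)$. If $x<y$ first differ at the node above, then $R(\CH_x)\subset R'\subset T_m\subset R(\CH_y)$.
\end{proof}

To treat surfaces other than the plane, we need a summand that does not interfere with Theorem~\ref{thm:DF}.

\begin{lem}\label{lem:summand}
Every connected, open, orientable surface $\mathcal F$ has a ribbon embedding $G\subset\rr^4$, built from a trivial disk by adding bands, such that the double branched cover of each compact stage $(B^4,G_n)$ embeds in a connected sum of copies of $E$.
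\end{lem}

\begin{proof}
Write $\mathcal F$ as a disk with a locally finite sequence of 1-handles. We choose the corresponding bands inductively, so that $\Sigma(B^4,G_n)$ embeds in a sum of copies of $E$ with simply connected complement. For the trivial disk, use $B^4\subset S^4$.

Choose any core arc for the next band. The band adds a 2-handle to the cover along the preimage of this arc, and each full twist in the band changes the framing by $\pm2$. The attaching circle bounds an immersed disk in the complement. Blowing up with $E$ at the double points makes the disk embedded. Each further blowup at a point of the disk shifts its framing by one, always in the same direction. For a suitable number of twists, we can therefore match the framings using at least one further blowup. The embedding then extends over the 2-handle. The last exceptional sphere meets the disk once, so the new complement is simply connected.
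\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Take $G$ from Lemma~\ref{lem:summand}, with no bands if $\mathcal F=\rr^2$. Form the boundary sum of $(B^4,S_0)$ with the initial trivial disk of $G$, away from all bands. Let $F$ be the surface obtained by attaching $\beta$ and then the bands of $G$. It is diffeomorphic to $\mathcal F$, and it is the standard plane if $\mathcal F=\rr^2$.

By Lemma~\ref{lem:seed}, Proposition~\ref{prop:stein} applies to $F$. Use Lemma~\ref{lem:nested} with $k=k_1$. For each $x$, take $\CH_x$ as the first Casson handle, and choose the remaining ones positive enough for Proposition~\ref{prop:stein}. This defines $(M_x,V_x)$, and Lemma~\ref{lem:homeo} gives (1).

Write $\Sigma_x=\Sigma(M_x,V_x)$ and $\widetilde R_x=\widetilde R(\CH_x)$, and identify $X$ with its lift $X_1$. Lemmas~\ref{lem:cover} and \ref{lem:nested} give
\[
X\subset\widetilde R_x\Subset\widetilde R_y\subset X\cup_\mu\CH_0\qquad\text{for }x<y.
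\]
The manifold $\Sigma_x$ is exhausted by boundary sums $Y_n\natural Z_n$. Here the $Y_n$ exhaust $\widetilde R_x$, and $Z_n$ is the cover of a compact stage of the part built from $G$. Since Casson handles embed in 2-handles, $Z_n$ embeds in some $\Sigma(B^4,G_m)$, and hence in a sum of copies of $E$. Consequently, by embeddings that fix $X$:
\begin{enumerate}
\item[(i)] every compact subset of $\widetilde R_x$ embeds in $\Sigma_x$;
\item[(ii)] every compact subset of $\Sigma_x$ embeds in $\widetilde R_x\# nE$ for some $n$.
\end{enumerate}

Suppose that uncountably many $\Sigma_x$ are diffeomorphic. The compact manifold $X$ has only countably many isotopy classes of embeddings in a given manifold. So for some $x<y$ there is a diffeomorphism $\Sigma_y\to\Sigma_x$ that is the identity on $X$. As $\widetilde R_y$ is homeomorphic to $\rr^4$, it contains an open topological ball $R_2$ with $\widetilde R_x\Subset R_2\Subset\widetilde R_y$. Composing (i), the diffeomorphism, and (ii) embeds $R_2$ in $\widetilde R_x\# nE$, fixing $X$. This contradicts Theorem~\ref{thm:DF} and proves (2).
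\end{proof}

\section{Braided surfaces and Fatou--Bieberbach domains}\label{sec:braid}

We now prove Theorem~\ref{thm:realize}. The shears used below change the boundary braid of a curve drastically. For this reason we do not keep track of the braid, but only of a disk in one of its pages.

\subsection{Marked surfaces}

\begin{defn}
A \emph{marked surface} is a triple $(B,S,\Pi)$ consisting of an oriented 4-ball $B$, a compact, oriented, properly embedded surface $S\subset B$, and an oriented disk $\Pi\subset\partial B$. We require that $\partial S$ miss $\partial\Pi$ and cross $\Pi$ transversely and positively.

A \emph{move} attaches a collar to $B$, extends $S$ and $\Pi$ across it as products, and makes one of the following changes.
\begin{itemize}
\item \emph{Birth:} add a small boundary-parallel disk bounded by a meridian of $\partial\Pi$.
\item \emph{Band:} given an arc in $\Pi$ that meets $\partial S$ exactly in its two endpoints, attach the band that inserts a positive half-twist along this arc just behind $\Pi$.
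\item \emph{Restriction:} replace $\Pi$ by a subdisk, possibly $\Pi$ itself.
\end{itemize}
A pair is \emph{positively built} if it is orientation-preservingly diffeomorphic to the union of an infinite sequence of marked surfaces obtained by moves from one with $S=\varnothing$.
\end{defn}

\begin{lem}\label{lem:movie}
If $V$ is a proper holomorphic curve in a standard Stein surface $M$, then $(M,V)$ is positively built.
\end{lem}

\begin{proof}
Let $\varphi$ be an exhausting, strictly plurisubharmonic Morse function with one critical point $p$. After a perturbation, $p\notin V$ and $\varphi|_V$ is Morse with distinct critical values. It has no maxima. By Gray's theorem, we can identify $M\setminus\{p\}$ with $S^3\times\rr$ so that the complex tangencies on every level form the standard contact structure. The regular levels of $V$ are then positively transverse links, and $V$ is positively tangent to the contact planes at its critical points. That is, $V$ is an ascending surface with positive critical points \cite{BO01,Hay21a}.

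We use two facts about such surfaces. First, after an isotopy, the links just below and above a critical level are transverse closed braids. Between them, the surface either adds a disk bounded by a meridian of the braid axis, or adds a band inserting a positive half-twist. See \cite[Lemma~3.5 and the proof of Theorem~4.3]{Hay21a} and \cite[Lemma~7.12]{JMZ21}. Second, between critical levels the surface is the trace of a transverse isotopy. Orevkov and Shevchishin \cite{OS03} prove the transverse Markov theorem by deforming such an isotopy, relative to its braided ends, into a sequence of braid isotopies, positive stabilizations and positive destabilizations.

Mark each braid by a page $\Pi$. A braid isotopy extends to an ambient isotopy preserving the pages, so it does not change the marked surface. A new strand is a birth, and a half-twist becomes a band move once it is rotated to lie just behind $\Pi$. The trace of a positive stabilization is a birth followed by a band move.

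For a destabilization, place $\Pi$ away from the crossing that is removed, and restrict it to a subdisk containing all strands except the disappearing one. The destabilizing isotopy is supported away from this subdisk, and afterwards the subdisk is isotopic to a full page. Thus a destabilization is a restriction.
\end{proof}

\subsection{Holomorphic models}
A \emph{chart} consists of the following data:
\begin{itemize}
\item global holomorphic coordinates $(z,w)$ on $\cc^2$, and a set $B=U\times D_b$, where $U\subset\cc$ is a smoothly bounded closed disk;
\item a smooth curve $C=\{p(z,w)=0\}\subset\{|w|<b\}$ that is unbranched over $\partial U$, where $p$ is a reduced monic polynomial in $w$ with coefficients holomorphic near $U$;
\item a disk $\Pi\subset\{z_0\}\times\operatorname{int}D_b$, where $z_0\in\partial U$, whose boundary misses $C$.
\end{itemize}
A chart determines a marked surface $(B,C\cap B,\Pi)$. The next lemma is a relative form of Rudolph's construction \cite{Rud83}.

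\begin{lem}\label{lem:move}
Any move on the marked surface of a chart is realized by a chart with the same coordinates and with $B'\supset B$. The new curve can be made arbitrarily $C^\infty$-close to $C$ near $B$.
\end{lem}

\begin{proof}
For a restriction there is nothing to prove. For a birth, multiply $p$ by $w-c$ with $c>b$, and increase $b$ to $b'>c$. Extend $\Pi$ by a thin finger that contains $(z_0,c)$ and no other new point of the curve. The 3-ball $U\times[c,b']$ shows that the new sheet is boundary-parallel, and that its boundary is isotopic to a meridian of $\partial\Pi$.

For a band, first enlarge $U$ slightly. Transport the given arc to an arc $\alpha$ in the fiber over a point $z_1\in\partial U$ just behind $z_0$. Join $z_1$ by an arc $\ell$ outside $U$ to a small closed disk $U_1$. Give $U_1$ an affine coordinate $\zeta\in D_1$ that equals $1$ at the end of $\ell$.

Over $\ell$, move the roots of $p(z_1,\cdot)$ by an isotopy that is supported near $\alpha$ and shrinks $\alpha$ to a short segment with endpoints $c\pm\eta$. Over $U_1$, replace these two roots by $c\pm\eta\sqrt\zeta$, and keep the others constant. The resulting monic polynomial has coefficients that are continuous on $U\cup\ell\cup U_1$ and holomorphic in its interior. By Mergelyan's theorem, we can approximate them by polynomials in $z$.

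Let $U'$ be a sufficiently thin disk neighborhood of $U\cup\ell\cup U_1$. Over $U'$, the new curve is smooth and has exactly one additional branch point. The monodromy around this point is the positive half-twist along $\alpha$, as required.
\end{proof}

The key step is to make a chart large without changing its marked surface.

\begin{lem}\label{lem:shear}
Given a chart and $\epsilon,\rho>0$, there is a chart with coordinates
\[
(z',w')=(w+f(z),\,z),
\]
where $f$ is a polynomial with $|f|<\epsilon$ on $U$, such that:
\begin{enumerate}
\item $B'=\{|z'|\le a,\ |w'|\le b'\}$ with $a,b'>\rho$, and $B\subset\operatorname{int}B'$;
\item the new curve agrees with $C$ on $B$, and the new marked surface is obtained from the old one by attaching a product collar.
\end{enumerate}
\end{lem}

\begin{proof}
By approximating a Riemann map, choose a polynomial $q$ that maps a slightly larger disk $U^+\supset U$ biholomorphically onto $D_r$, where $r>1$ and $|q|<1$ on $U$. Take $U^+$ so close to $U$ that $C$ is defined over $U^+$, lies in $\{|w|<b\}$ there, and is unbranched over $U^+\setminus\operatorname{int}U$. We use $\zeta=q(z)$ as a coordinate on $U^+$.

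Fix $a>\max(\rho,b+1)$, and fix $b'>\rho$ with $U^+\subset\operatorname{int}D_{b'}$. Set $f=q^N$ for a large integer $N$. Then $|f|<\epsilon$ on $U$, and (1) holds.

Let $C'$ be the part of $C$ over $U^+$. Once $r^N>a+b$, we have $|z'|>a$ on $\partial C'$. Hence $C'\cap B'$ is closed in $B'$, misses $\{|w'|=b'\}$, and is proper over the $z'$-disk. It is therefore defined by a monic polynomial in $w'$.

For $\theta\in[0,1]$, put
\[
h_\theta=\zeta^N+\theta w,\qquad Q_\theta=\{z\in U^+,\ |w|\le b,\ |h_\theta|\le a\}.
\]
Each $Q_\theta$ is a disk bundle over the $w$-disk and contains $B$. On the face $\{|h_\theta|=a\}$ we have $1<|\zeta|<r$. The slopes $dw/d\zeta$ of $C$ are bounded on this annulus, independently of $N$. So for large $N$,
\[
\frac{d}{d\zeta}\big(h_\theta|_C\big)=N\zeta^{N-1}+\theta\,\frac{dw}{d\zeta}\neq0
\]
at every point of $C$ in this face. It follows that $C$ is transverse to the face, and that its boundary is transverse to the level sets of $h_\theta$ in the face. In particular, taking $\theta=1$ shows that $C'$ is unbranched over $\{|z'|=a\}$.

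Each of these level sets consists of $N$ disjoint graphs over the $w$-disk. Now $Q_0=\{|\zeta|\le a^{1/N}\}\times D_b$ is obtained from $B$ by adding a collar along $\partial U\times D_b$ in which $C$ is a product. This collar carries $\Pi$ into one of the graphs. Following that graph as $\theta$ varies, isotopy extension gives a diffeomorphism $(Q_0,C\cap Q_0)\to(Q_1,C\cap Q_1)$ that fixes $B$. It carries $\Pi$ to a disk $\Pi'$ in a fiber of $h_1=z'$. This completes the new chart.

It remains to compare $Q_1$ with $B'$. The flow $(\zeta,w)\mapsto(e^t\zeta,e^{Nt}w)$ multiplies $h_1$ by $e^{Nt}$. It therefore exhibits $B'\cap\{z\in U^+\}$ as $Q_1$ with a collar added along the face $\{|w|=b\}$. The rest of $B'$ is the product of the $z'$-disk with the annulus $D_{b'}\setminus\operatorname{int}U^+$, which is another collar. Both collars miss $C'$ and $\Pi'$, so (2) follows.
\end{proof}

\subsection{Passing to the limit}

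\begin{proof}[Proof of Theorem~\ref{thm:realize}]
By Lemma~\ref{lem:movie}, $(M,V)$ is the union of a sequence of marked surfaces related by moves. Start with a chart whose curve is empty. At the $n$th step, realize the $n$th move by Lemma~\ref{lem:move}, and then apply Lemma~\ref{lem:shear} with $\rho=n$.

We obtain balls $B_n\subset\operatorname{int}B_{n+1}\subset\cc^2$ and curves $C_n$ such that $(B_n,C_n\cap B_n)$ is identified with the $n$th marked surface. Let $\Phi_n\in\operatorname{Aut}(\cc^2)$ be the coordinates of the $n$th chart, with the interchanges of $z$ and $w$ undone. Then
\[
\Phi_n(B_n)\supset D_n\times D_n,\qquad |\Phi_{n+1}-\Phi_n|<\epsilon_n\ \text{ on }B_n.
\]
Moreover, $C_{n+1}\cap B_n$ is the image of $C_n\cap B_n$ under a diffeomorphism of $B_n$ that is $\epsilon_n$-close to the identity in the $C^n$ norm. Each $\epsilon_n>0$ can be chosen after the $n$th chart has been fixed.

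Put $\Omega=\bigcup B_n$. If the $\epsilon_n$ decrease fast enough, then $\Phi_n$ converges on $\Omega$ to a holomorphic map $\Phi$ that is injective on each $B_{n-1}$ and satisfies $\Phi(B_n)\supset D_{n-1}\times D_{n-1}$. Thus $\Phi\colon\Omega\to\cc^2$ is a biholomorphism. This is the familiar push-out method; see \cite[\S4.4]{For17}.

Likewise, the $C_n$ converge smoothly on each $B_m$ to a smooth complex curve $C_\infty$, which is closed in $\Omega$. The identifications of any fixed marked surface change at later steps only by the small diffeomorphisms above. For rapidly decreasing $\epsilon_n$ they therefore converge to an embedding, and for the $m$th marked surface its image contains $B_{m-1}$. Together these limits give an orientation-preserving diffeomorphism $(M,V)\to(\Omega,C_\infty)$. The required curve is $\Phi(C_\infty)$.
\end{proof}

\begin{rem}\label{rem:disk}
If $V$ is nonempty and connected, we can arrange that $C_\infty$ carries a nonconstant bounded holomorphic function. Once $C_n$ is nonempty, we carry along a holomorphic function $g_n$ defined near $C_n\cap B_n$ with $|g_n|<1$, starting with one that is nonconstant on the curve.

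At a birth, extend $g_n$ by zero on the new sheet. At a band, extend it continuously over the part of the new curve above $\ell\cup U_1$, with modulus less than one and equal to zero above $U_1$. Approximate this extension by a holomorphic function using the Mergelyan--Bishop theorem, and only then choose $U'$, thin enough to retain the bound. In Lemma~\ref{lem:shear}, take $U^+$ close enough to $U$ to retain the bound. With sufficiently good approximations, the $g_n$ converge on $C_\infty$ to the desired function.
\end{rem}

\section{Exotically knotted holomorphic curves in $\cc^2$}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
On a proper holomorphic curve, the squared distance from a generic point is a strictly subharmonic Morse function. So a translate of the curve is ribbon.

Conversely, let $F$ be an oriented ribbon surface. After a translation and a rescaling, we may assume that $F\cap B^4$ is empty or a trivial disk. Choose the Casson handles in Proposition~\ref{prop:stein} successively, each sufficiently positive. The resulting pair $(M,V)$ is homeomorphic to $(\rr^4,F)$ by Lemma~\ref{lem:homeo}, and it is diffeomorphic to $\cc^2$ with a proper holomorphic curve by Theorem~\ref{thm:realize}. Both maps preserve orientation, so this curve is topologically isotopic to $F$.
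\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:realize} to each pair $(M_x,V_x)$ from Theorem~\ref{thm:family}. This gives proper holomorphic curves in $\cc^2$, indexed by $\{0,1\}^{\mathbb N}$, that are diffeomorphic to $\mathcal F$ and topologically isotopic to the single surface $F$. Each diffeomorphism type occurs only countably often among their double branched covers, so continuum many types occur. Keep one curve for each type.

When $\mathcal F=\rr^2$, the surface $F$ is the standard plane. By Remark~\ref{rem:disk} and the uniformization theorem, the curves can then be taken to be biholomorphic to the unit disk.
\end{proof}

\end{document}
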